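\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rema}{Remark}
\newcommand{\F}{\mathbb{F}}

\title{The growth of $p$-groups with a given number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the groups of order $p^n$ with $d$ generators when $d$ grows with $n$. We show that there are $p^{\Psi+O(n^{17/6})}$ of them, where $\Psi$ is the maximum of $td^2(n-td)/2$ over the positive integers $t$. The growth rate thus changes its form at each of the points $d/n=1/3,1/5,1/7,\ldots$, and below the first of these almost no group is powerful or of class $2$. When $n$ is large compared with $d^k$ and small compared with $d^{k+1}$, the number of groups is $p^{(k/(4k+4)+o(1))dn^2}$.
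\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ is any prime and $\log$ stands for $\log_p$. All groups other than free groups are finite $p$-groups. All our estimates are uniform in $p$.

We write $d(G)$ for the least number of generators of $G$, $\Phi(G)$ for its Frattini subgroup and $\gamma_j(G)$ for the terms of its lower central series. The group $G$ is \emph{powerful} \cite{LM} if $[G,G]\leq G^p$ for odd $p$, or $[G,G]\leq G^4$ for $p=2$. For $1\leq d\leq n$, let $f(n,d)$ be the number of isomorphism classes of groups $G$ of order $p^n$ with $d(G)=d$.

Higman \cite{Hi} and Sims \cite{Si} proved that there are $p^{2n^3/27+o(n^3)}$ groups of order $p^n$; see also \cite{BNV}. Recently Li and Qiao \cite{LQ} and Su and Xia \cite{SX} sharpened this and showed that almost all of these groups have class $2$. These results concern the sum of $f(n,d)$ over all $d$, which is dominated by the terms with $d$ close to $2n/3$.

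In \cite{HT}, following \cite{TW}, de las Heras and Traustason found the growth of the powerful and of the powerfully solvable groups of exponent $p^2$. They count presentations with a given number of generators and then optimise over that number. For powerful groups with $d\geq n/2$ generators the count has leading exponent $d^2(n-d)/2$. Higman's groups of class $2$ give the same exponent. At the other extreme, when $d$ is fixed, $\log f(n,d)$ is quadratic in $n$ by the work of Mann \cite{Ma}; see Lubotzky \cite{Lu} for arbitrary finite groups. Jaikin-Zapirain \cite{JZ} placed it between $(d-1)n^2/4$ and $(d-1)n^2/2$, up to $o(n^2)$.

Here we ask for the growth of \emph{all} groups with $d$ generators in the range between these extremes. To our knowledge it has not been determined before. It turns out that $d^2(n-d)/2$ is only the first of infinitely many answers. Put
$$\Psi(n,d)=\max\left\{\tfrac12\, t\,d^2(n-td):\ t=1,2,3,\ldots\right\}.$$

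\begin{theo}\label{A}
For all $1\leq d\leq n$ we have
$$\log f(n,d)=\Psi(n,d)+O(n^{17/6}).$$
In particular, if $t$ is a positive integer and $d/n\to x$ as $n\to\infty$, then
$$\frac{\log f(n,d)}{n^3}\longrightarrow \frac{t\,x^2(1-tx)}{2}\qquad\mbox{whenever}\qquad \frac1{2t+1}\leq x\leq\frac1{2t-1}.$$
\end{theo}

\begin{theo}\label{B}
Let $k$ be a fixed positive integer, and suppose that $d^k/n\to0$ and $n/d^{k+1}\to0$. Then
$$\log f(n,d)=\left(\frac{k}{4(k+1)}+o(1)\right)dn^2.$$
\end{theo}

Thus if $d$ is about $n^{\theta}$, the coefficient of $dn^2$ is $1/8$ for $1/2<\theta<1$, it is $1/6$ for $1/3<\theta<1/2$, it is $3/16$ for $1/4<\theta<1/3$, and so on. Maximising over $d$ in Theorem \ref{A} returns the constant $2/27$.

The idea of controlling commutators by a subgroup with few generators is due to Sims \cite{Si}, as is the device of splitting the generators into blocks. His subgroup accounts for all commutators, and it may need as many generators as the whole group. We use the following weaker notion, for which a small example always exists.

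\begin{defi}
Let $k\geq1$. A subset $B$ of $G$ is a \emph{$k$-core} if, for every $j\geq 1$, the group $\gamma_j(G)/\gamma_{j+1}(G)$ is generated by the images of the left-normed commutators $[g_1,\ldots,g_j]$ that have all but at most $k$ of their entries in $B$.
\end{defi}

The paper is organised as follows. In Section 2 we show that every group of order $p^n$ has a $k$-core of size $O_k(n^{1/(k+1)})$. In Section 3 we use cores to bound the number of relations of a group. Section 4 contains the upper bounds for the growth, and in Section 5 we construct enough groups to match them. In Section 6 we compare the result with the growth of powerful groups and of groups of class $2$.

\section{Cores}

We begin with some linear algebra. Let $V$ and $M$ be finite-dimensional vector spaces over $\F_p$ with a bilinear map $M\times V\to M$, written as a product. Suppose that, for some fixed $e\in M$, the space $M$ is spanned by the elements $ev_1\cdots v_l$ with $l\geq0$ and $v_1,\ldots,v_l\in V$. For a subspace $U$ of $V$, let $M_i(U)$ be the span of those elements in which at most $i$ of $v_1,\ldots,v_l$ lie outside $U$. Let $N=\dim M\geq1$.

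\begin{lemm}\label{round}
For every $U\leq V$ and $j\geq1$ there is a subspace $U'\geq U$ of $V$ such that $\dim U'\leq\dim U+\lceil 2jN^{1/j}\rceil$ and
$$M_i(U)\leq M_{i-\lfloor i/j\rfloor}(U')\qquad\mbox{for all }i\geq0.$$
\end{lemm}

\begin{proof}
Write $M_i=M_i(U)$ and $s=\lceil 2jN^{1/j}\rceil$. By an \emph{$i$-product} we mean an element
$$z\,v_1\pi_1\,v_2\pi_2\cdots v_j\pi_j,$$
where $z\in M_i$, $v_1,\ldots,v_j\in V$, and each of $\pi_1,\ldots,\pi_j$ is a possibly empty word in elements of $U$. Then $M_{i+j}$ is spanned by $M_{i+j-1}$ and the $i$-products. For $W\leq V$, let $N_i(W)$ be the span of $M_{i+j-1}$ and those $i$-products in which at least one of $v_1,\ldots,v_j$ lies in $W$.

We claim that there is a subspace $W$ of dimension at most $s$ with $N_i(W)=M_{i+j}$ for all $i\geq 0$. Suppose not, and choose $u_1,\ldots,u_{s+j}\in V$ independently and uniformly at random. For each $j$-element subset $I$ of $\{1,\ldots,s+j\}$, let $W_I$ be the span of the $u_\nu$ with $\nu\notin I$. By assumption we can choose $i=i(I)$, $z\in M_i$ and $\pi_1,\ldots,\pi_j$, depending only on $W_I$, so that the multilinear map
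$$V^j\to M_{i+j}/N_i(W_I),\qquad (v_1,\ldots,v_j)\mapsto z\,v_1\pi_1\cdots v_j\pi_j+N_i(W_I)$$
is non-zero. Let $y_I$ be the $i$-product obtained by substituting the $u_\nu$ with $\nu\in I$, in order, for $v_1,\ldots,v_j$. These vectors are independent of $W_I$ as random variables. A non-zero multilinear map in $j$ variables is non-zero at a proportion at least $(1-1/p)^j\geq2^{-j}$ of the points. So for some choice of $u_1,\ldots,u_{s+j}$, the number of sets $I$ with $y_I\notin N_{i(I)}(W_I)$ is at least
$$2^{-j}\binom{s+j}{j}\geq 2^{-j}\left(\frac{s+j}{j}\right)^j>N.$$
Consider those of these sets that have a given value $i(I)=i$. If $I'\neq I$ are two of them, then $I'$ has an element outside $I$, and so $y_{I'}\in N_i(W_I)$. As $y_I\notin N_i(W_I)$, the corresponding elements $y_I$ of $M_{i+j}$ are linearly independent modulo $M_{i+j-1}$. Summing over $i$, we find at most $N$ such sets. This contradiction proves the claim.

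Now let $U'=U+W$ and $\psi(i)=i-\lfloor i/j\rfloor$. The function $\psi$ is non-decreasing and $\psi(i+j)=\psi(i)+j-1$. We show by induction that $M_i\leq M_{\psi(i)}(U')$, which is clear for $i<j$. The space $M_{i+j}=N_i(W)$ is spanned by $M_{i+j-1}$ and by elements of $M_i$ multiplied by words with at most $j-1$ letters outside $U'$. Hence
$$M_{i+j}\leq M_{\psi(i+j-1)}(U')+M_{\psi(i)+j-1}(U')\leq M_{\psi(i+j)}(U').\qedhere$$
\end{proof}

\begin{theo}\label{core}
For each $k\geq1$ there is a constant $C_k\geq1$ such that, for all $n\geq1$, every group of order at most $p^n$ has a $k$-core with at most $C_kn^{1/(k+1)}$ elements.
\end{theo}

\begin{proof}
Let $G$ be such a group. Consider the graded Lie algebra
$$\mathfrak g=\bigoplus_{j\geq1}\gamma_j(G)/\gamma_j(G)^p\gamma_{j+1}(G),$$
which is generated by its first component $V=G/\Phi(G)$. Let $M=\F_pe\oplus\mathfrak g$, with $ev=v$ and $zv=[z,v]$ for $z\in\mathfrak g$ and $v\in V$. Then $N=\dim M\leq n+1$.

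The spaces $M_i(0)$ increase strictly until they reach $M$, so $M=M_N(0)$. If $M=M_i(U)$ with $i\geq k+2$, then Lemma \ref{round} with $j=k+2$ allows us to replace $i$ by a number that is at most $(1-\frac1{2k+4})i$. After $O_k(\ln N)$ such steps we have $M=M_{k+1}(U)$. One more step, with $j=k+1$, gives $M=M_k(U)$, where now
$$\dim U=O_k\big(N^{1/(k+2)}\ln N+N^{1/(k+1)}\big)=O_k(n^{1/(k+1)}).$$
Let $B\subseteq G$ be a lift of a basis of $U$. By multilinearity, the commutators of length $j$ with at most $k$ entries outside $B$ generate $\gamma_j(G)/\gamma_{j+1}(G)$ modulo its Frattini subgroup. They therefore generate it.
\end{proof}

From now on we write $m=C_kn^{1/(k+1)}$. By multilinearity, the exceptional entries in the definition of a $k$-core can be taken from any given generating set of $G$.

Let $G=G_0>G_1>\cdots>G_n=1$ be a central series with factors of order $p$. We say that a subgroup $Y$ \emph{covers} $l$ if $Y\cap G_{l-1}\not\leq G_l$. The number of indices covered by $Y$ is $\log|Y|$.

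\begin{lemm}\label{series}
Let $G=\langle x_1,\ldots,x_d\rangle$ have order $p^n$, and let $H$ be a subgroup of order $p^h$ that contains a $k$-core of $G$. There is a central series as above, together with elements $a_l\in G_{l-1}\setminus G_l$ and sets $I_l\subseteq\{1,\ldots,d\}$, such that
$$|I_l|\leq k,\qquad a_l\in\langle H,\,x_i:i\in I_l\rangle\qquad(1\leq l\leq n).$$
Furthermore, after renumbering $x_1,\ldots,x_d$, the number
$$\sigma=\sum_{i=0}^{d-1}\log|G:\langle H,x_1,\ldots,x_i\rangle|$$
satisfies the following.
\begin{enumerate}
\item[(a)] $\sigma\leq\frac{k}{k+1}(d+1)(n-h)$.
\item[(b)] If $k=1$ and $n-h=(\tau+\theta)d$, with $\tau$ an integer and $0\leq\theta<1$, then $\sigma\leq\frac12(\tau+\theta^2)d^2+n$.
\end{enumerate}
\end{lemm}

\begin{proof}
We refine each factor $\gamma_j(G)/\gamma_{j+1}(G)$ from the bottom up. First we go through a composition series of the image of $H\cap\gamma_j(G)$, taking $a_l\in H$ and $I_l=\emptyset$. Then we adjoin, one at a time, generating commutators whose entries lie in $H$ apart from at most $k$ of the $x_i$. We use powers of these commutators to get steps of order $p$. This gives the series, and $I_l$ is empty for exactly $h$ values of $l$.

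Put $\max\emptyset=0$. The subgroup $\langle H,x_1,\ldots,x_i\rangle$ covers every $l$ with $\max I_l\leq i$. Hence $\sigma\leq\sum_l\max I_l$, and we renumber the generators so as to minimise the right-hand side.

Under a random renumbering, the mean of $\max I_l$ is $(d+1)|I_l|/(|I_l|+1)$. This proves (a).

For (b), let $t_i$ be the number of $l$ with $I_l=\{i\}$. We have $t_1\geq\cdots\geq t_d$. Let $d_\nu$ be the number of $i$ with $t_i\geq\nu$. Then $\sum_l\max I_l=\sum_i it_i=\sum_{\nu\geq1} d_\nu(d_\nu+1)/2$. Since $0\leq d_\nu\leq d$ and $\sum d_\nu=(\tau+\theta)d$, convexity gives $\sum d_\nu^2\leq(\tau+\theta^2)d^2$.
\end{proof}

We also need to compare the lower central series of a subgroup with that of the whole group. For $K\leq J$ put
$$c(J,K)=\sum_{j\geq1}\log|\gamma_j(J):\gamma_j(K)\gamma_{j+1}(J)|.$$
This is at most $\log|J|$, but it can be much larger than $\log|J:K|$.

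\begin{lemm}\label{delete}
Let $J=\langle X_0,X_1,\ldots,X_r\rangle$ have order at most $p^n$, where $X_0$ contains a $k$-core of $J$ and $r\geq1$. Let $K_i=\langle X_\nu:\nu\neq i\rangle$. Then $c(J,K_i)\leq kn/r$ for some $1\leq i\leq r$.
\end{lemm}

\begin{proof}
The group $A=\gamma_j(J)/\gamma_{j+1}(J)$ is generated by the images $w_1,w_2,\ldots$ of commutators of length $j$ whose entries lie in $X_0$, apart from at most $k$ entries taken from $X_1,\ldots,X_r$. Let
$$p^{e_\mu}=|\langle w_1,\ldots,w_\mu\rangle:\langle w_1,\ldots,w_{\mu-1}\rangle|,$$
so that $\sum e_\mu=\log|A|$. Any subset of the $w_\mu$ generates a subgroup whose order is at least the product of the corresponding $p^{e_\mu}$. Hence the contribution of $A$ to $c(J,K_i)$ is at most the sum of the $e_\mu$ for which $w_\mu$ uses $X_i$. Each $w_\mu$ uses at most $k$ of $X_1,\ldots,X_r$, and so $\sum_{i=1}^rc(J,K_i)\leq k\log|J|$.
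\end{proof}

\section{Presentations}

Let $F$ be a finitely generated free group, and let $R$ be a normal subgroup of $F$ of $p$-power index. We write $R^*=[R,F]R^p$. Then $R/R^*$ is an elementary abelian central subgroup of the finite $p$-group $F/R^*$. Its dimension counts the relations of $F/R$ and is at least $\dim H^2(F/R,\F_p)$. Our aim is to bound this dimension in terms of the number $\sigma$ of Lemma \ref{series}.

The next lemma is a relative version of the classical estimate for the Schur multiplier in \cite{GNY}.

\begin{lemm}\label{relative}
Let $E=\langle X_0,X_1\rangle$ and $K=\langle X_0\rangle$, and let $Z$ be an elementary abelian central subgroup of $E$. Put $t=\log|E:KZ|$ and $c=c(E/Z,KZ/Z)$. Then
$$\log|E:K|\leq(|X_0|+1)\,t+|X_1|\,(c+1).$$
\end{lemm}

\begin{proof}
Let $L=\bigoplus L_j$, with $L_j=\gamma_j(E)/\gamma_{j+1}(E)$, be the associated Lie ring of $E$. Write $\bar x$ for the image of $x\in E$ in $L_1$. For $Y\leq E$ let $Y_j$ be the image of $Y\cap\gamma_j(E)$ in $L_j$, so that $|E:Y|=\prod_j|L_j:Y_j|$. Put $t_j=\log|L_j:(KZ)_j|$. Let $\Gamma_j$ be the image of $\gamma_j(K)$ in $L_j$, and put $c_j=\log|L_j:\Gamma_j+Z_j|$. Then $\sum t_j=t$ and $\sum c_j=c$.

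The group $L_1/K_1$ is generated by $|X_1|$ elements, so the image of $Z$ in it has order at most $p^{|X_1|}$. Hence $\log|L_1:K_1|\leq t+|X_1|$.

Now let $j\geq1$ and $S=\sum_{x\in X_0}[L_j,\bar x]$. For $x\in X_0$, commutation with $\bar x$ maps $(KZ)_j$ into $K_{j+1}$. Therefore
$$\log|S+K_{j+1}:K_{j+1}|\leq|X_0|\,t_j.$$
By the Jacobi identity, the elements $a\in L$ with $[L,a]\leq\sum_{x\in X_0}[L,\bar x]$ form a subring. It contains $\bar x$ for all $x\in X_0$, and thus contains $\Gamma_j$. Hence $[\Gamma_j,L_1]\leq S$. So for $v\in X_1$, commutation with $\bar v$ maps $\Gamma_j+Z_j$ into $S$. As $L_{j+1}=S+\sum_{v\in X_1}[L_j,\bar v]$, we get $\log|L_{j+1}:S|\leq|X_1|c_j$. Thus
$$\log|L_{j+1}:K_{j+1}|\leq|X_0|\,t_j+|X_1|\,c_j,$$
and the lemma follows by summing over $j$.
\end{proof}

We will remove the generators one block at a time. Lemma \ref{delete} lets us keep the term involving $c$ small while hardly disturbing their order.

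\begin{prop}\label{relations}
Let $k,r\geq1$ be integers with $r^2\leq d\leq n$. Let $F$ be free on $y_1,\ldots,y_b,x_1,\ldots,x_d$, and let $J=F/R$ be a group of order at most $p^n$. Let $J_i$ be the image in $J$ of $\langle y_1,\ldots,y_b,x_1,\ldots,x_i\rangle$. Then
$$\log|R:R^*|\leq\sum_{i=0}^{d-1}\log|J:J_i|+O_k\big((d/r+b+r^2m)\,n\big).$$
\end{prop}

\begin{proof}
We work in $E=F/R^*$, with $Z=R/R^*$. Let $s=r^2$ and $\ell=\lceil d/s\rceil\leq2d/s$. Extend the list $x_1,\ldots,x_d$ by copies of the identity, and cut it into $s$ consecutive blocks of length $\ell$. Put $J_i=J$ for $i>d$.

We construct subgroups $E=E_s\geq E_{s-1}\geq\cdots\geq E_r$ with the following property. The group $E_\nu$ is generated by $\nu$ of the blocks, among them the first $\nu-r$, and by at most $b+(s-\nu)m$ \emph{extra} elements, among them $y_1,\ldots,y_b$. Write $Q_\nu=E_\nu Z/Z$.

Suppose that $E_\nu$ has been constructed and $\nu>r$. By Theorem \ref{core}, the group $Q_\nu$ has a $k$-core with at most $m$ elements. Lift these to $E_\nu$ and add them to the extra elements. Apply Lemma \ref{delete} to $Q_\nu$, where $X_0$ consists of the extra elements and the first $\nu-r$ blocks, and $X_1,\ldots,X_r$ are the other $r$ blocks of $E_\nu$. We find that one of these $r$ blocks can be deleted so that the remaining generators generate a subgroup $E_{\nu-1}$ with $c(Q_\nu,Q_{\nu-1})\leq kn/r$. This completes the construction.

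Put $b'=b+sm$ and $q_\nu=\log|J:Q_\nu|$, so that $q_s=0$. Lemma \ref{relative}, applied to $E_\nu$ and $Z\cap E_\nu$, gives
$$\log|E_\nu:E_{\nu-1}|\leq\big((\nu-1)\ell+b'+1\big)(q_{\nu-1}-q_\nu)+\ell\,(kn/r+1).$$
The same lemma with $X_0=\emptyset$ gives $\log|E_r|\leq(r\ell+b'+1)(n+1)$. We add these inequalities and sum by parts. Since $q_r\leq n$, $r\ell\leq2d/r$ and $s\ell\leq2d$, the result is
$$\log|E|\leq\ell\sum_{r<\nu<s}q_\nu+O_k\big((d/r+b')\,n\big).$$
Finally $Q_\nu\geq J_{(\nu-r)\ell}$, so $\ell q_\nu$ is at most the sum of $\log|J:J_i|$ over the range $(\nu-r-1)\ell\leq i<(\nu-r)\ell$. These ranges are disjoint, and the result follows.
\end{proof}

The bound from \cite{GNY} for the number of relations of a $d$-generator group of order $p^n$ has leading term $dn$. We can now improve on this when $d$ is large. We will see in Section 5 that the new constant is best possible.

\begin{coro}\label{H2}
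Fix $k\geq1$. If $|G|=p^n$, $d(G)=d$ and $n/d^{k+1}\to0$, then
$$\dim H^2(G,\F_p)\leq\left(\frac{k}{k+1}+o(1)\right)dn.$$
\end{coro}

\begin{proof}
Let $y_1,\ldots,y_b$ map to a $k$-core with $b\leq m=o(d)$. Apply Lemma \ref{series}(a) and Proposition \ref{relations}, letting $r$ tend to infinity so slowly that $r^2m=o(d)$.
\end{proof}

\section{Growth}

In this section we prove the upper bounds. We build a group by $n$ successive central extensions, as is usual in this subject. The point is that, for a suitable subgroup $H$, only the steps covered by $H$ offer a significant number of choices. Thus $\log f(n,d)$ is essentially bounded by $h\sigma$, and Lemma \ref{series} shows that $h$ and $\sigma$ cannot both be large.

\begin{theo}\label{upper}
Let $k,r\geq1$ be integers with $r^2\leq d\leq n$, and put
$$\Delta=\big(d/r+r^2n^{1/(k+1)}+r^{2k+2}\big)\,n^2.$$
Then
$$\log f(n,d)\leq\frac{k}{4(k+1)}\,dn^2+O_k(\Delta).$$
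If $k=1$, we also have $\log f(n,d)\leq\Psi(n,d)+O(\Delta)$.
\end{theo}

\begin{proof}
Let $b=\lfloor m+d/r\rfloor$, and let $F$ be free on $X=\{y_1,\ldots,y_b,x_1,\ldots,x_d\}$. Cut $x_1,\ldots,x_d$ into $r^2$ blocks, each of length at most $2d/r^2$. Let $\mathcal T$ be the collection of all sets of at most $k+1$ blocks, so that $|\mathcal T|=O_k(r^{2k+2})$. For $T\in\mathcal T$, let $F_T$ be generated by $y_1,\ldots,y_b$ and the blocks in $T$. These objects are fixed once and for all. Now let $G$ be a group of order $p^n$ with $d(G)=d$.

\medskip
\noindent\emph{Step 1. The choice of generators.}
Take a $k$-core $B_0$ of $G$ with $|B_0|\leq m$. Among the subsets $B\supseteq B_0$ of $G$, choose one that maximises
$$\log|\langle B\rangle|-\frac{rn}{d}\,|B|.$$
Comparison with $B_0$ shows that $|B|\leq b$. Let $H=\langle B\rangle$ and $h=\log|H|$. By maximality,
\begin{equation}\label{price}
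\log|\langle H,S\rangle:H|\leq\frac{rn}{d}\,|S|\qquad\mbox{for all }S\subseteq G.
\end{equation}
Apply Lemma \ref{series} to $H$ and a set of $d$ generators of $G$, obtaining $G_l$, $a_l$, $I_l$ and $\sigma$. Define an epimorphism $F\to G$ by mapping $x_1,\ldots,x_d$ to these generators, numbered as in that lemma, and $y_1,\ldots,y_b$ to the elements of $B$ and copies of the identity. Let $Y_T$ be the image of $F_T$. It contains $H$, and by \eqref{price},
\begin{equation}\label{small}
\log|Y_T:H|\leq2(k+1)\,n/r.
\end{equation}

Let $R_l$ be the preimage of $G_l$ in $F$, so that $R_0=F$ and $F/R_n\cong G$. Let $\mathcal T_l$ be the set of those $T\in\mathcal T$ for which $Y_T$ does not cover $l$. Put
$$S_l=R_{l-1}^*\prod_{T\in\mathcal T_l}(R_{l-1}\cap F_T),\qquad \delta_l=\log|R_{l-1}:S_l|.$$
Then $S_l\leq R_l<R_{l-1}$, and $R_l/S_l$ is a hyperplane in the vector space $R_{l-1}/S_l$. Notice that $S_l$ depends only on $R_{l-1}$ and $\mathcal T_l$. Given these, there are thus at most $p^{\delta_l}$ possibilities for $R_l$. We next bound $\sum\delta_l$.

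\medskip
\noindent\emph{Step 2. The indices covered by $H$.}
Apply Proposition \ref{relations} to $J=G/G_{l-1}$. The index of a subgroup does not increase on passing to a quotient, and so
$$\delta_l\leq\log|R_{l-1}:R_{l-1}^*|\leq\sigma+O_k\big((d/r+r^2m)\,n\big).$$
Hence the $h$ indices covered by $H$ contribute at most $h\sigma+O_k(\Delta)$.

\medskip
\noindent\emph{Step 3. The other indices.}
For $1\leq i\leq n$, choose a preimage $\alpha_i\in F$ of $a_i$ that is a word in $y_1,\ldots,y_b$ and the $x_j$ with $j\in I_i$. For each $x\in X$, the commutator $[\alpha_i,x]$ involves at most $k+1$ blocks, so we can fix $T(i,x)\in\mathcal T$ with $[\alpha_i,x]\in F_{T(i,x)}$. Whenever $Y_T$ covers $i$, choose $\beta_{T,i}\in F_T$ with image in $G_{i-1}\setminus G_i$.

Fix $l$, and let $N_i=\langle\alpha_{i+1},\ldots,\alpha_{l-1}\rangle$ for $0\leq i<l$. The group $F/R_{l-1}$ satisfies relations of the following forms, where $1\leq i<l$ and $x\in X$.
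\begin{enumerate}
\item[(i)] $[\alpha_i,x]=w$, where $w$ is a word in the $\beta_{T,j}$ with $T=T(i,x)$ and $i<j<l$.
\item[(ii)] $\beta_{T,i}=w$ with $w\in N_{i-1}$, for each $T$ such that $Y_T$ covers $i$.
\item[(iii)] $\alpha_i^p=w$ with $w\in N_i$.
\item[(iv)] $x=w$ with $w\in N_0$.
\end{enumerate}
For (i) we use the fact that $[\alpha_i,x]$ maps into $Y_T\cap G_i$.

The corresponding relators span $R_{l-1}/R_{l-1}^*$. Indeed, impose them on $F/R_{l-1}^*$. If the image of $N_i$ in the resulting group is normal, then (i), (ii) and (iii) show that $\alpha_i$ is central and of order dividing $p$ modulo this image. By downward induction, the image of each $N_i$ is normal and has order at most $p^{l-1-i}$. By (iv), the whole group then has order at most $p^{l-1}=|F:R_{l-1}|$, as required.

A relator of type (i) lies in $R_{l-1}\cap F_{T(i,x)}$. It therefore lies in $S_l$ unless $Y_{T(i,x)}$ covers $l$. Counting the relators of the other three types, we get
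$$\delta_l\leq\#\{(i,x):\ Y_{T(i,x)}\mbox{ covers }l\}+(|\mathcal T|+1)\,n+|X|.$$
By \eqref{small}, each $Y_T$ covers at most $2(k+1)n/r$ indices that are not covered by $H$. The sum of $\delta_l$ over all $l$ not covered by $H$ is thus at most
$$n|X|\cdot2(k+1)\,n/r+(|\mathcal T|+1)\,n^2+n|X|=O_k(\Delta).$$

\medskip
\noindent\emph{Step 4. The product $h\sigma$.}
We have shown that $\sum_l\delta_l\leq h\sigma+O_k(\Delta)$. By Lemma \ref{series}(a),
$$h\sigma\leq\frac{k}{k+1}(d+1)\,h(n-h)\leq\frac{k}{4(k+1)}\,dn^2+n^2.$$
Now suppose that $k=1$, and write $n-h=(\tau+\theta)d$ as in Lemma \ref{series}(b). Assume first that $\tau\geq1$, and put $u=n/d-\tau$, so that $h=(u-\theta)d$. We have the identity
$$(1-\theta^2)\,\tau u+\theta^2(\tau+1)(u-1)-(\tau+\theta^2)(u-\theta)=\theta(1-\theta)(\tau-\theta),$$
whose right-hand side is non-negative. Hence
$$h\sigma\leq\tfrac12d^3\max\{\tau u,\ (\tau+1)(u-1)\}+n^2\leq\Psi(n,d)+n^2.$$
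If $\tau=0$, we use the fact that $H\Phi(G)$ has index at least $p^{d-b}$ in $G$. This gives $h\leq n-d+b$, and so
$$h\sigma\leq\tfrac12d^2(n-d+b)+n^2\leq\Psi(n,d)+O(\Delta).$$

\medskip
\noindent\emph{Step 5. The count.}
We now have $\sum_l\delta_l\leq D$, where $D$ does not depend on $G$ and has the form of either of the two bounds in the statement. There are at most $2^{n|\mathcal T|}$ possibilities for the sequence $(\mathcal T_l)$ and at most $(D+1)^n$ for the sequence $(\delta_l)$. Once these are fixed, Step 1 leaves at most $p^{D}$ possibilities for the chain $R_1,\ldots,R_n$, which determines $G$. As $\log(D+1)=O_k(n)$, we conclude that $\log f(n,d)\leq D+O_k(\Delta)$.
\end{proof}

\section{Groups with many central extensions}

For the lower bounds we follow Higman \cite{Hi} and Mann \cite{Ma} in taking quotients of a single group by subspaces of its centre. What we need is a group in which this central subgroup is as large as Corollary \ref{H2} allows.

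\begin{lemm}\label{quotients}
Let $d(\Gamma)=d$, and let $Z\leq\Phi(\Gamma)$ be an elementary abelian central subgroup of order $p^z$. If $u=n-\log|\Gamma:Z|$ satisfies $0\leq u\leq z$, then
$$\log f(n,d)\geq u(z-u)-dn.$$
\end{lemm}

\begin{proof}
There are at least $p^{u(z-u)}$ subgroups $W$ of index $p^u$ in $Z$. Each quotient $\Gamma/W$ has order $p^n$ and $d(\Gamma/W)=d$. A given group $G$ of order $p^n$ arises from at most $p^{dn}$ of these subgroups, as there are at most $|G|^d$ homomorphisms from $\Gamma$ to $G$.
\end{proof}

Let $D_j$ be the $j$th dimension subgroup over $\F_p$ of the free group of rank $e$. It consists of the elements that the Magnus embedding sends to $1$ plus terms of degree at least $j$. Let $\omega_j=\log|D_j:D_{j+1}|$. By Lazard \cite{La}, $\omega_j$ is the dimension of the $j$th component of the free restricted Lie algebra on $e$ generators. It is therefore the sum of the Witt numbers $W_e(j/p^i)$ over the powers $p^i$ dividing $j$. In particular
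$$\omega_1=e,\qquad \binom e2\leq\omega_2\leq\binom{e+1}2,\qquad\omega_j=\frac{e^j}j+O_j(e^{j/2}).$$

\begin{prop}\label{examples}
For all $k,e\geq1$ and $\tau\geq0$ there is a group $\Gamma$ with $d(\Gamma)=e+\tau$ that has an elementary abelian central subgroup $Z\leq\Phi(\Gamma)$ such that
\begin{align*}
\log|Z|&=\tau(e^{k+1}-\omega_{k+1})+\omega_{k+1},\\
\log|\Gamma:Z|&=\tau(1+e+\cdots+e^k)+\omega_1+\cdots+\omega_k.
\end{align*}
\end{prop}

\begin{proof}
Let $\mathbb A=\mathbb A_0\oplus\cdots\oplus\mathbb A_{k+1}$ be the free associative $\F_p$-algebra with identity on $\xi_1,\ldots,\xi_e$, modulo the terms of degree greater than $k+1$. Let $P$ be the group generated by the units $1+\xi_i$. Then $\log|P|=\omega_1+\cdots+\omega_{k+1}$, and
$$C=P\cap(1+\mathbb A_{k+1})=1+\Lambda$$
for a subspace $\Lambda$ of $\mathbb A_{k+1}$ of dimension $\omega_{k+1}$. The subgroup $C$ is elementary abelian and central in $P$, and $\Lambda$ is an ideal of $\mathbb A$.

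The group $P$ acts by right multiplication on $A=\mathbb A/\Lambda$. This module is generated by $1$, the subgroup $C$ acts trivially on it, and $P$ acts trivially on $\mathbb A_{k+1}/\Lambda$. Take
$$\Gamma=A^\tau\rtimes P,\qquad Z=(\mathbb A_{k+1}/\Lambda)^\tau\times C.$$
Then $Z$ is central and elementary abelian, and the orders are as stated. The group $\Gamma$ is generated by $e+\tau$ elements. Taking the constant terms in $A^\tau$ and the linear terms in $P$ gives an epimorphism $\Gamma\to\F_p^{\,\tau+e}$ whose kernel contains $Z$. Hence $d(\Gamma)=e+\tau$ and $Z\leq\Phi(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The upper bound is Theorem \ref{upper} with $k=1$ and $r=\lfloor d^{1/6}\rfloor$, for which $\Delta=O(n^{17/6})$.

For the lower bound, notice that $f(n,d)\geq1$ and $\Psi(n,d)\leq dn^2/8$. We can therefore assume that $n$ is large and that $d>n^{5/6}$. Choose $t$ attaining the maximum in $\Psi(n,d)$. Then $td\leq n$, and so $t\leq n^{1/6}$. Apply Proposition \ref{examples} with $k=1$, $\tau=t-1$ and $e=d-t+1$. We get
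$$\log|\Gamma:Z|=te+t-1\leq td,\qquad z=\log|Z|\geq t\binom e2=\frac{td^2}2-O(n^{7/6}).$$
Thus $u=n-\log|\Gamma:Z|$ satisfies $n-td\leq u\leq n\leq z$. By Lemma \ref{quotients},
$$\log f(n,d)\geq(n-td)\,z-n^2-dn\geq\Psi(n,d)-O(n^{13/6}).$$
For the last statement of the theorem, observe that $t(n-td)\geq(t+1)(n-(t+1)d)$ if and only if $d/n\geq1/(2t+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The hypotheses imply that $d\to\infty$ and $n^{1/(k+1)}=o(d)$. If $r$ tends to infinity slowly enough, then $\Delta=o(dn^2)$, and Theorem \ref{upper} gives the upper bound.

For the lower bound take $\tau=\lfloor n/(2d^k)\rfloor$ and $e=d-\tau$ in Proposition \ref{examples}. Then $\tau\to\infty$ and $\tau=o(d)$, so that
\begin{equation}\label{sharp}
\log|\Gamma:Z|=\left(\frac12+o(1)\right)n,\qquad\log|Z|=\left(\frac{k}{k+1}+o(1)\right)\frac{dn}2.
\end{equation}
Now apply Lemma \ref{quotients}, in which $u=(1/2+o(1))n$.
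\end{proof}

\begin{rema}
As $Z\leq\Phi(\Gamma)$, we have $\dim H^2(\Gamma/Z,\F_p)\geq\log|Z|$. By \eqref{sharp}, the groups $\Gamma/Z$ show that the constant in Corollary \ref{H2} cannot be lowered for any $k$.
\end{rema}

\section{Powerful groups and groups of class $2$}

We finish by seeing how much of the growth is due to the two classical families.

\begin{lemm}\label{classical}
Among the groups $G$ of order $p^n$ with $d(G)=d$, at most $p^{d(d+1)(n-d)/2}$ are powerful, and at most $4^np^{d(d+1)(n-d)/2}$ have class at most $2$.
\end{lemm}

\begin{proof}
Let $F$ be free on $x_1,\ldots,x_d$, and suppose that $F/R$ is powerful. It satisfies $\binom d2$ relations that express the commutators $[x_i,x_j]$ as products of $p$th powers, or of fourth powers if $p=2$. Imposing these on $F/R^*$ gives a powerful group. Every subgroup of a powerful group with $d$ generators is generated by $d$ elements \cite{LM}. Hence $\log|R:R^*|\leq\binom d2+d$. A powerful group $G$ is reached from $G/\Phi(G)$ by $n-d$ central extensions of order $p$, and all the intermediate quotients are powerful. This gives the first bound.

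If $G$ has class at most $2$, there are at most $4^n$ possibilities for the pair of abelian groups $G/[G,G]$ and $[G,G]$. Lift a basis of the first to $G$. Then $G$ is determined by $d$ powers and $\binom d2$ commutators of these lifts, all of which lie in the group $[G,G]$ of order at most $p^{n-d}$.
\end{proof}

\begin{theo}
Suppose that $d/n\to x$ as $n\to\infty$, where $0<x<1$.
\begin{enumerate}
\item[(a)] If $x\geq1/3$, then the number of groups $G$ of order $p^n$ and class $2$ with $d(G)=d$ is $f(n,d)^{1+o(1)}$.
\item[(b)] If $x<1/3$, then the proportion of the groups counted by $f(n,d)$ that are powerful or have class at most $2$ is at most
$$p^{-(x^2(1-3x)/2+o(1))\,n^3}.$$
\end{enumerate}
\end{theo}

\begin{proof}
For $x\geq1/3$ the limit in Theorem \ref{A} is given by $t=1$. The corresponding groups in Section 5 have $\tau=0$ and $k=1$, and hence have class at most $2$. At most $2^n$ of them are abelian, which proves (a). For (b), compare Lemma \ref{classical} with the term $t=2$ of $\Psi(n,d)$, using $x^2(1-2x)-x^2(1-x)/2=x^2(1-3x)/2$.
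\end{proof}

\begin{rema}
Theorem \ref{A} describes the transition at $n\asymp d$. We have not determined the corresponding transitions at $n\asymp d^k$ for $k\geq2$, where Theorem \ref{upper} gives only an upper bound. The range $d=n^{o(1)}$ is also outside the scope of Theorem \ref{B}.
\end{rema}

\end{document}
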